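\documentclass[12pt, a4paper, reqno]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}{Problem}
\newtheorem{rlemma}[theorem]{Realization Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mc}[1]{\mathcal{#1}}
\def\<{\langle}
\def\>{\rangle}
\def\qedref#1{\hfill$\square_{\ref{#1}}$\par\medskip}

\title{First countability does not yield a small basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve Gruenhage's basis problem for first countable spaces. In ZFC there is an uncountable, zero-dimensional, first countable Hausdorff space in which no uncountable subspace is metrizable or embeds into the Sorgenfrey line. In fact there are $2^{\omega_1}$ such spaces, no two of which have homeomorphic uncountable subspaces. Hence the least size of a basis for the uncountable first countable regular spaces is $2^{\omega_1}$.
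\end{abstract}

\maketitle

\section{Introduction}

Regular spaces are assumed to be Hausdorff. A \emph{basis} for a class $\mc K$ of spaces is a family $\mc F\subset\mc K$ such that every member of $\mc K$ contains a homeomorphic copy of a member of $\mc F$.

Juh\'asz, Soukup and Szentmikl\'ossy \cite{JSSz} looked for simple uncountable subspaces that a first countable space of uncountable weight has to contain. They showed that weakly separated subspaces need not exist. Shelah \cite{Sh} showed that, consistently, neither do subspaces with an irreducible base.

The main conjecture about unavoidable subspaces is due to Gruenhage \cite{G90}; see also \cite{T98}. It says that under PFA the uncountable regular spaces have a three element basis: a set of reals of size $\omega_1$ with the metric, the Sorgenfrey and the discrete topology. Gruenhage \cite{G89} proved this for cometrizable spaces. Moore \cite{M} refuted the general conjecture with his L-space, and showed that there is no basis of size $\omega_1$. But under $\mathrm{MA}_{\omega_1}$ no L-space is first countable \cite{Sz}, and the following case remained open \cite{GM}.

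\begin{problem}
Is it consistent that these three spaces form a basis for the uncountable first countable regular spaces?
\end{problem}

Further positive results under PFA were obtained by Farhat \cite{F} and by Peng and Todor\v cevi\'c \cite{PT}. We prove that the answer is negative, and that no basis is smaller than the trivial one. The examples even lie in first countable compact spaces. We do not settle the case of subspaces of perfectly normal compact spaces, also discussed in \cite{GM}.

\begin{definition}\label{df:ws}
A space $Y$ is \emph{weakly separated} if its points have neighbourhoods $V_y$, $y\in Y$, such that $y\notin V_z$ or $z\notin V_y$ whenever $y\ne z$. It is \emph{semimetrizable} if there is a symmetric function $d:Y^2\to[0,\infty)$, vanishing exactly on the diagonal, such that the $d$-balls about each point form a neighbourhood base at that point.
\end{definition}

\begin{theorem}\label{tm:main}
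Let $1\le n<\omega$. There are zero-dimensional, first countable Hausdorff spaces $X_\nu=\<\omega_1,\tau_\nu\>$, for $\nu<2^{\omega_1}$, such that
\begin{enumerate}[(a)]
\item $X_\nu^n$ has no uncountable weakly separated subspace;
\item if $Y\subset X_\nu$ is uncountable, then $Y^{n+1}$ has an uncountable discrete subspace;
\item if $\nu\ne\mu$, then every continuous map from a subspace of $X_\nu$ into $X_\mu$ has countable range;
\item $X_\nu$ is semimetrizable, has a coarser separable metrizable topology, and has a first countable Hausdorff compactification.
\end{enumerate}
Consequently $X_\nu$ is hereditarily Lindel\"of and hereditarily separable, and no uncountable subspace of it is metrizable, has a countable network, or embeds into the Sorgenfrey line. The least size of a basis for the uncountable first countable regular spaces is $2^{\omega_1}$.
\end{theorem}

The exponent in (a) cannot be raised to $\omega$. Indeed, under MA a first countable Hausdorff space of size less than $2^\omega$ has a countable network if its countable power has no uncountable weakly separated subspace; see \cite{JSSz,JSSz2}. A regular Lindel\"of semimetrizable space without a countable network was constructed from CH by Berney \cite{B}.

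The function $\rho$ used below, and the idea of reading a value from a label attached to a stationary set, come from Todor\v cevi\'c \cite{T87}. Labels which are themselves functions are used in \cite{M}. Claim \ref{cl:copy} is a ZFC counterpart of the amalgamation of twin conditions in \cite{JSSz} and \cite{Sh}.

\medskip
\noindent{\sl Proof.}
Let $\rho:[\omega_1]^2\to\omega$ be Todor\v cevi\'c's subadditive function (\cite{T87}, see also \cite[Section 3.1]{T07}). We regard $\rho$ as symmetric and set $\rho(\alpha,\alpha)=0$. For $\alpha<\omega_1$ and $k<\omega$ put
\[
F_k(\alpha)=\{\xi\le\alpha:\rho(\xi,\alpha)\le k\}.
\]
We use only the following two properties of $\rho$. The second is a restatement of its two subadditivity inequalities.
\begin{enumerate}
\item[(R1)] $F_k(\alpha)$ is finite.
\item[(R2)] If $\xi\in F_k(\alpha)$, then $F_k(\xi)=F_k(\alpha)\cap(\xi+1)$.
\end{enumerate}
In particular $\rho(\xi,\eta)\le k$ for all $\xi,\eta\in F_k(\alpha)$. Applying (R2) at every level from $k$ on, we also obtain:
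\begin{enumerate}
\item[(R3)] If $\xi\in F_k(\alpha)$ and $\zeta\in\xi\setminus F_k(\xi)$, then $\rho(\zeta,\alpha)=\rho(\zeta,\xi)$.
\end{enumerate}

A \emph{label} is a pair $\<q,h\>$, where $q<\omega$, $h:\omega\to[\omega]^{\le n}$, and $h(j)=\emptyset$ for all but finitely many $j$. The set $L$ of labels is countable. We associate a space $X$ with each \emph{labelling} $\Lambda:\omega_1\to L$. For the moment $\Lambda$ is fixed and arbitrary.

If $F_k(\alpha)=\{\alpha_1<\dots<\alpha_p\}$, then the \emph{$k$-type} of $\alpha$ consists of the matrix $\<\rho(\alpha_i,\alpha_j):1\le i,j\le p\>$ and the sequence $\<\Lambda(\alpha_i):1\le i\le p\>$. We call $\alpha$ and $\beta$ \emph{$k$-twins}, and write $\alpha\equiv_k\beta$, if they have the same $k$-type. Their \emph{twin function} is then the increasing bijection $\sigma:F_k(\alpha)\to F_k(\beta)$. From (R1) and (R2) we get the following.
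\begin{enumerate}[(T1)]
\item There are only countably many $k$-types.
\item If $\alpha\equiv_k\beta$ with twin function $\sigma$, $\xi\in F_k(\alpha)$ and $j\le k$, then $\xi\equiv_j\sigma(\xi)$ with twin function $\sigma\restriction F_j(\xi)$.
\item If $\alpha\ne\beta$ and $k\ge\rho(\alpha,\beta)$, then $\alpha\not\equiv_k\beta$, because one of $F_k(\alpha)$, $F_k(\beta)$ is a proper initial segment of the other.
\item If $\alpha\equiv_k\beta$, then $F_k(\alpha)\cap F_k(\beta)$ is an initial segment of both sets, and the twin function is the identity on it.
\end{enumerate}
For distinct $0$-twins $\xi,\eta$ let $\Delta(\xi,\eta)$ be the largest $k$ with $\xi\equiv_k\eta$.

For each $\gamma<\omega_1$ we define a relation $\xi\sim_\gamma\eta$ on $\omega_1$, read ``$\gamma$ \emph{accepts} $\<\xi,\eta\>$'', by recursion on $\xi$. If $\xi=\eta$, then $\xi\sim_\gamma\eta$. If $\xi\not\equiv_0\eta$, then $\xi\not\sim_\gamma\eta$. In the remaining case let $k=\Delta(\xi,\eta)$, let $\sigma:F_k(\xi)\to F_k(\eta)$ be the twin function, and put
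\begin{equation}\label{eq:s}
s_\gamma(\xi,\eta)=\min\bigl(\{\xi\}\cup\{\zeta\in F_k(\xi)\cap\xi:\zeta\not\sim_\gamma\sigma(\zeta)\}\bigr).
\end{equation}
With $\<q,h\>=\Lambda(s_\gamma(\xi,\eta))$, let
\begin{equation}\label{eq:C}
C_\gamma(\xi,\eta)=
\begin{cases}
h(|F_q(\xi)|)&\text{if $q\le k$,}\\
\emptyset&\text{otherwise,}
\end{cases}
\end{equation}
and declare that
\begin{equation}\label{eq:acc}
\xi\sim_\gamma\eta\iff\rho(\eta,\gamma)\in C_\gamma(\xi,\eta).
\end{equation}
Finally, for $\alpha<\omega_1$ and $m<\omega$ put
\begin{equation}\label{eq:U}
U(\alpha,m)=\{\gamma:\gamma\equiv_m\alpha\text{ and }\xi\sim_\gamma\sigma(\xi)\text{ for all }\xi\in F_m(\alpha)\},
\end{equation}
where $\sigma:F_m(\alpha)\to F_m(\gamma)$ is the twin function. Then $\alpha\in U(\alpha,m+1)\subset U(\alpha,m)$.

Two features of the recursion matter. Formula \eqref{eq:s} treats an accepted pair just like a pair of equal ordinals, and this will make the sets $U(\alpha,m)$ clopen. The set in \eqref{eq:C} has at most $n$ elements. This will let us force a rejection at an ordinal whose label we have chosen, and that label then decides the pairs we are interested in.

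\begin{claim}\label{cl:copy}
Let $\gamma\in U(\alpha,m)$, with twin function $\sigma:F_m(\alpha)\to F_m(\gamma)$. If $\rho(\xi,\alpha)\le m$ and $\eta\in F_m(\alpha)$, then
\[
\xi\sim_\gamma\sigma(\eta)\iff\xi\sim_\alpha\eta.
\]
\end{claim}

\noindent{\sl Proof of Claim \ref{cl:copy}.}
We use induction on $\xi$, which may be larger than $\alpha$. If $\xi=\eta$, then both sides hold, the left one by \eqref{eq:U}.

Let $\xi\ne\eta$. The set $F_m(\max(\xi,\alpha))$ includes $F_m(\xi)\cup F_m(\alpha)$. So $\rho(\xi,\eta)\le m$, and $\rho(\zeta,\alpha)\le m$ for all $\zeta\in F_m(\xi)$. By (T2) and (T3),
\[
\xi\not\equiv_m\eta\equiv_m\sigma(\eta).
\]
If $\xi\not\equiv_0\eta$, then both sides fail. Otherwise $\Delta(\xi,\eta)$ and $\Delta(\xi,\sigma(\eta))$ are the same number $k<m$. Let $\varphi:F_k(\xi)\to F_k(\eta)$ be the twin function. Then $\sigma\circ\varphi$ is the twin function of $\xi$ and $\sigma(\eta)$. By the induction hypothesis,
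\[
\zeta\sim_\gamma\sigma(\varphi(\zeta))\iff\zeta\sim_\alpha\varphi(\zeta)
\qquad\text{for all }\zeta\in F_k(\xi)\cap\xi.
\]
Hence $s_\gamma(\xi,\sigma(\eta))=s_\alpha(\xi,\eta)$, and so $C_\gamma(\xi,\sigma(\eta))=C_\alpha(\xi,\eta)$. Since $\rho(\sigma(\eta),\gamma)=\rho(\eta,\alpha)$, the claim follows from \eqref{eq:acc}.
\qedref{cl:copy}

Suppose that $m\ge\max(j,\rho(\alpha,\beta))$ and $\gamma\in U(\alpha,m)$. Then $\gamma\equiv_j\beta$ iff $\alpha\equiv_j\beta$. If both hold, apply Claim \ref{cl:copy} to each $\xi\in F_j(\beta)$ and the corresponding $\eta\in F_j(\alpha)$. In either case we get
\[
\gamma\in U(\beta,j)\iff\alpha\in U(\beta,j).
\]
Thus the families $\{U(\alpha,m):m<\omega\}$ are neighbourhood bases of a topology on $\omega_1$ in which every $U(\beta,j)$ is clopen. This is the space $X$. By (T3), $\alpha\notin U(\beta,\rho(\alpha,\beta))$ for $\alpha\ne\beta$. So $X$ is first countable, zero-dimensional and Hausdorff.

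\begin{claim}\label{cl:sym}
$\gamma\in U(\alpha,m)$ iff $\alpha\in U(\gamma,m)$.
\end{claim}

\noindent{\sl Proof of Claim \ref{cl:sym}.}
We may assume that $\alpha\equiv_m\gamma$. Call $\<\xi,\eta\>$ \emph{$j$-balanced} if $\xi\in F_j(\alpha)$, $\eta\in F_j(\gamma)$, $\xi\equiv_j\eta$, and their twin function $\sigma$ satisfies
\begin{equation}\label{eq:bal}
\rho(\zeta,\alpha)=\rho(\sigma(\zeta),\gamma)\qquad\text{for all }\zeta\in F_j(\xi).
\end{equation}
Corresponding elements of $F_m(\alpha)$ and $F_m(\gamma)$ form $m$-balanced pairs. So it suffices to prove, by induction on $\xi$, that $\xi\sim_\gamma\eta$ iff $\eta\sim_\alpha\xi$ whenever $\<\xi,\eta\>$ is $j$-balanced for some $j$.

This is clear if $\xi=\eta$. Otherwise let $k=\Delta(\xi,\eta)\ge j$, and let $\sigma:F_k(\xi)\to F_k(\eta)$ be the twin function. For $\zeta\in F_k(\xi)\setminus F_j(\xi)$, (R3) gives
\[
\rho(\zeta,\alpha)=\rho(\zeta,\xi)=\rho(\sigma(\zeta),\eta)=\rho(\sigma(\zeta),\gamma).
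\]
Therefore $\<\xi,\eta\>$ is $k$-balanced, and so is $\<\zeta,\sigma(\zeta)\>$ for each $\zeta\in F_k(\xi)$. By the induction hypothesis $\sigma$ maps $s_\gamma(\xi,\eta)$ to $s_\alpha(\eta,\xi)$, so these two ordinals have the same label. As $|F_q(\xi)|=|F_q(\eta)|$ for $q\le k$, we get $C_\gamma(\xi,\eta)=C_\alpha(\eta,\xi)$. Finally $\rho(\eta,\gamma)=\rho(\xi,\alpha)$ by \eqref{eq:bal}.
\qedref{cl:sym}

\begin{claim}\label{cl:few}
Let $\delta\ne\delta'$ be $K$-twins with $F_K(\delta)\cap\delta=F_K(\delta')\cap\delta'$. Then there is $C\in[\omega]^{\le n}$ such that, for every $\gamma$ with $\delta'\in F_K(\gamma)$,
\[
\delta\sim_\gamma\delta'\iff\rho(\delta',\gamma)\in C.
\]
\end{claim}

\noindent{\sl Proof of Claim \ref{cl:few}.}
Let $\delta'\in F_K(\gamma)\cap F_K(\gamma^*)$. We have to show that $C_\gamma(\delta,\delta')=C_{\gamma^*}(\delta,\delta')$. Write $R=F_K(\delta')\cap\delta'$. By (R3),
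\begin{equation}\label{eq:coh}
\rho(\eta,\gamma)=\rho(\eta,\delta')=\rho(\eta,\gamma^*)\qquad\text{for all }\eta\in\delta'\setminus R.
\end{equation}
Call a pair $\<\xi,\eta\>$ of distinct $0$-twins \emph{good} if $\eta\le\delta'$ and $R\subset F_k(\xi)\cap F_k(\eta)$, where $k=\Delta(\xi,\eta)$. The pair $\<\delta,\delta'\>$ is good. We show by induction on $\xi$ that $C_\gamma(\xi,\eta)=C_{\gamma^*}(\xi,\eta)$ for all good pairs.

Let $\sigma:F_k(\xi)\to F_k(\eta)$ be the twin function of a good pair, and let $\zeta\in F_k(\xi)\cap\xi$. If $\sigma(\zeta)=\zeta$, then both $\gamma$ and $\gamma^*$ accept $\<\zeta,\sigma(\zeta)\>$. If $\sigma(\zeta)\ne\zeta$, then by (T4) both $\zeta$ and $\sigma(\zeta)$ lie above every element of $R$. Hence $\sigma(\zeta)\in\delta'\setminus R$, and $R\subset F_k(\zeta)\cap F_k(\sigma(\zeta))$ by (R2). Since $\Delta(\zeta,\sigma(\zeta))\ge k$, the pair $\<\zeta,\sigma(\zeta)\>$ is good. By the induction hypothesis and \eqref{eq:coh}, $\gamma$ accepts it iff $\gamma^*$ does.

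It follows that $s_\gamma(\xi,\eta)=s_{\gamma^*}(\xi,\eta)$, and so $C_\gamma(\xi,\eta)=C_{\gamma^*}(\xi,\eta)$.
\qedref{cl:few}

\begin{claim}\label{cl:many}
Let $I$ be finite, and for $i\in I$ let $\<\beta^t_i:t<\omega_1\>$ be an injective sequence in $\omega_1$. Then all but countably many $\delta<\omega_1$ have the following property: for each $c<\omega$ there are uncountably many $t$ such that $\delta<\beta^t_i$ and $\rho(\delta,\beta^t_i)>c$ for all $i\in I$.
\end{claim}

\noindent{\sl Proof of Claim \ref{cl:many}.}
Otherwise a single $c$ witnesses the failure for all $\delta$ in some countably infinite set $E$. For every sufficiently large $t$ we then have $\sup E<\beta^t_i$ for all $i\in I$, and $E\subset\bigcup_{i\in I}F_c(\beta^t_i)$. This contradicts (R1).
\qedref{cl:many}

We now choose the labellings. Give $L$ the discrete topology. By the Hewitt--Marczewski--Pondiczery theorem, the product of $2^{\omega_1}$ copies of $L$ has a dense subset $\{z_\theta:\theta<\omega_1\}$. Partition $\omega_1$ into stationary sets $S_\theta$, $\theta<\omega_1$. For $\nu<2^{\omega_1}$ and $\delta\in S_\theta$ put $\Lambda_\nu(\delta)=z_\theta(\nu)$. Then, for all $\nu\ne\mu$ and $\lambda,\lambda'\in L$,
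\begin{equation}\label{eq:stat}
\{\delta:\Lambda_\nu(\delta)=\lambda\text{ and }\Lambda_\mu(\delta)=\lambda'\}\text{ is stationary.}
\end{equation}
Let $X_\nu$ be the space associated with $\Lambda_\nu$, with basic neighbourhoods $U_\nu(\alpha,m)$.

We shall use Fodor's lemma in the following form. If each $\delta$ in a stationary set is assigned a finite subset of $\delta$ and an element of a fixed countable set, then both assignments are constant on a stationary subset.

Parts (a) and (c) of the theorem rest on the next lemma.

\begin{rlemma}\label{lm:real}
Let $\nu\ne\mu$ and $m<\omega$. For $t<\omega_1$ let $\<\alpha^t_0,\dots,\alpha^t_n\>\in\omega_1^{\,n+1}$, and assume that the ordinals $\alpha^t_n$ are pairwise distinct. Then there are $t\ne u$ such that
\begin{equation}\tag{$*$}
\alpha^u_i\in U_\nu(\alpha^t_i,m)\text{ for all }i<n,\quad\text{and}\quad\alpha^u_n\notin U_\mu(\alpha^t_n,0).
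\end{equation}
\end{rlemma}

\noindent{\sl Proof.}
Passing to an uncountable subsequence, we may assume that for each $i\le n$ the $m$-types of $\alpha^t_i$ with respect to $\Lambda_\nu$ and $\Lambda_\mu$ do not depend on $t$. Write
\[
F_m(\alpha^t_i)=\{\alpha^t_{i,1}<\dots<\alpha^t_{i,p_i}\}.
\]
Thus $\alpha^t_{i,p_i}=\alpha^t_i$ and $|F_m(\alpha^t_{i,j})|=j$. We may also assume that each map $t\mapsto\alpha^t_{i,j}$ is constant or injective. Let $J$ be the set of pairs $\<i,j\>$ for which it is injective, and let $I$ be the set of their first coordinates. Then $\<n,p_n\>\in J$. For $i\in I$ the map $t\mapsto\alpha^t_i$ is not constant, so it is injective.

Put
\begin{equation}\label{eq:h}
h(j)=\{\rho(\alpha^t_{i,j},\alpha^t_i):i<n\text{ and }1\le j\le p_i\}.
\end{equation}
This does not depend on $t$, and $\<m,h\>$ is a label. Let $h_0$ be the function with constant value $\emptyset$. By \eqref{eq:stat} the set
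\[
S=\{\delta:\Lambda_\nu(\delta)=\<m,h\>\text{ and }\Lambda_\mu(\delta)=\<0,h_0\>\}
\]
is stationary. Remove from $S$ the countably many exceptions in Claim \ref{cl:many} for the sequences $\<\alpha^t_i:t<\omega_1\>$, $i\in I$.

Fix $\delta\in S$. Use Claim \ref{cl:many} $2n+1$ times, each time with $c$ above the values of $\rho$ already chosen. This gives uncountable sets $T_e\subset\omega_1$ and numbers $r(e,i)$, for $e\le2n$ and $i\in I$, such that
\begin{enumerate}[(i)]
\item $\delta<\alpha^t_{i,j}$ and $\rho(\delta,\alpha^t_i)=r(e,i)$ whenever $t\in T_e$ and $\<i,j\>\in J$;
\item the sets $\{r(e,i):i\in I\}$, $e\le2n$, are pairwise disjoint.
\end{enumerate}
Choose $k\ge m$ above all the $r(e,i)$. By (T1) there are distinct $t(e),v(e)\in T_e$, for $e\le 2n$, such that
\begin{enumerate}
\item[(iii)] $\alpha^{t(e)}_i\equiv_k\alpha^{v(e)}_i$ for all $i\le n$, with respect to both labellings.
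\end{enumerate}
Then choose $K\ge k$ such that
\begin{enumerate}
\item[(iv)] $\rho(\alpha^{t(e)}_{i,j},\alpha^{v(e)}_{i,j})\le K$ for all $e\le2n$ and $\<i,j\>\in J$.
\end{enumerate}

All these objects depend on $\delta$. By Fodor's lemma there are distinct $\delta,\delta'\in S$ which give the same $r$, $k$ and $K$, and which satisfy
\begin{enumerate}
\item[(v)] $F_K(\delta)\cap\delta=F_K(\delta')\cap\delta'$;
\item[(vi)] $\delta\equiv_K\delta'$, and $\alpha^{v(e)}_i\equiv_K\alpha^{v'(e)}_i$ for all $e\le2n$ and $i\le n$, with respect to both labellings.
\end{enumerate}
Here $t(e),v(e)$ are the indices chosen for $\delta$, and $v'(e)$ is the index chosen in place of $v(e)$ for $\delta'$.

Apply Claim \ref{cl:few} to $\delta,\delta'$, once for each labelling. The two resulting sets have at most $2n$ elements together. By (ii) there is $e\le2n$ such that no $r(e,i)$ belongs to either of them. Put $t=t(e)$, $v=v(e)$ and $u=v'(e)$. For $i\in I$ we have $\delta'<\alpha^u_i$ and $\rho(\delta',\alpha^u_i)=r(e,i)\le K$. So, for both labellings,
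\begin{equation}\label{eq:rej}
\text{$\alpha^u_i$ does not accept $\<\delta,\delta'\>$ for any $i\in I$.}
\end{equation}

\begin{claim}\label{cl:read}
Let $\<i,j\>\in J$, $\xi=\alpha^t_{i,j}$, $\eta=\alpha^u_{i,j}$ and $\gamma=\alpha^u_i$. With respect to either labelling, $\xi$ and $\eta$ are distinct $m$-twins and $s_\gamma(\xi,\eta)=\delta$.
\end{claim}

\noindent{\sl Proof of Claim \ref{cl:read}.}
Let $\eta^*=\alpha^v_{i,j}$. By (iii), (vi) and (T2) we have $\xi\equiv_k\eta^*\equiv_K\eta$. Also $\xi\ne\eta^*$, because $\<i,j\>\in J$ and $t\ne v$. So $\xi\not\equiv_K\eta^*$ by (iv) and (T3). Hence $\xi\ne\eta$, and $l=\Delta(\xi,\eta)$ satisfies $k\le l<K$.

By (i), $\delta<\xi$ are both in $F_l(\alpha^t_i)$, and $\delta'<\eta$ are both in $F_l(\gamma)$. By (R2), $F_l(\delta)$ is an initial segment of $F_l(\xi)$, and $F_l(\delta')$ is an initial segment of $F_l(\eta)$. By (v), (vi) and (T2),
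\[
F_l(\delta)\cap\delta=F_l(\delta')\cap\delta'.
\]
So the twin function $F_l(\xi)\to F_l(\eta)$ fixes every element below $\delta$ and maps $\delta$ to $\delta'$. Now \eqref{eq:s} and \eqref{eq:rej} give $s_\gamma(\xi,\eta)=\delta$.
\qedref{cl:read}

Consider first $\Lambda_\nu$. Let $i<n$ and $\gamma=\alpha^u_i$. If $\<i,j\>\in J$, then Claim \ref{cl:read}, \eqref{eq:C} and \eqref{eq:h} give
\[
\rho(\alpha^u_{i,j},\gamma)\in h(j)=C_\gamma(\alpha^t_{i,j},\alpha^u_{i,j}),
\]
so $\alpha^t_{i,j}\sim_\gamma\alpha^u_{i,j}$. If $\<i,j\>\notin J$, the same relation holds because the two ordinals are equal. Hence $\alpha^u_i\in U_\nu(\alpha^t_i,m)$.

Now consider $\Lambda_\mu$, and let $\gamma=\alpha^u_n$. Claim \ref{cl:read} for $\<n,p_n\>$ shows that $t\ne u$ and $C_\gamma(\alpha^t_n,\alpha^u_n)=\emptyset$. Since $\alpha^t_n\in F_0(\alpha^t_n)$, it follows that $\alpha^u_n\notin U_\mu(\alpha^t_n,0)$. This proves $(*)$.
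\qedref{lm:real}

We can now verify the statements of the theorem.

\smallskip
(a) Suppose that $X_\nu^n$ has an uncountable weakly separated subspace. Then there are $m<\omega$ and distinct points $\<\alpha^t_i:i<n\>$, $t<\omega_1$, which are weakly separated by the neighbourhoods $\prod_{i<n}U_\nu(\alpha^t_i,m)$. Apply Lemma \ref{lm:real} with $\alpha^t_n=t$ and any $\mu\ne\nu$. We get $t\ne u$ such that $\alpha^u_i\in U_\nu(\alpha^t_i,m)$ for all $i<n$. By Claim \ref{cl:sym}, also $\alpha^t_i\in U_\nu(\alpha^u_i,m)$ for all $i<n$. This is a contradiction.

\smallskip
(b) By Claim \ref{cl:many}, for all but countably many $\delta$ there are $\gamma^\delta_0,\dots,\gamma^\delta_n\in Y$ above $\delta$ such that the numbers $\rho(\delta,\gamma^\delta_i)$ are pairwise distinct. By Fodor's lemma there is a stationary set $S$ on which the maximum $K$ of these numbers, the set $F_K(\delta)\cap\delta$ and the $K$-type of $\delta$ are constant.

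Let $\delta\ne\delta'$ be in $S$, and suppose that $\gamma^{\delta'}_i\in U_\nu(\gamma^\delta_i,K)$ for all $i\le n$. By (R2), $\delta$ has the same position in $F_K(\gamma^\delta_i)$ as $\delta'$ has in $F_K(\gamma^{\delta'}_i)$. So every $\gamma^{\delta'}_i$ accepts $\<\delta,\delta'\>$. This contradicts Claim \ref{cl:few}, because the $n+1$ numbers $\rho(\delta',\gamma^{\delta'}_i)$ are distinct. Hence the points $\<\gamma^\delta_0,\dots,\gamma^\delta_n\>$, $\delta\in S$, are distinct and form a discrete subspace of $Y^{n+1}$.

\smallskip
(c) Suppose that $Y\subset X_\nu$ and that $f:Y\to X_\mu$ is continuous with uncountable range. There are $m<\omega$ and points $\alpha^t\in Y$, $t<\omega_1$, with distinct images, such that
\[
f[Y\cap U_\nu(\alpha^t,m)]\subset U_\mu(f(\alpha^t),0)\qquad\text{for all }t<\omega_1.
\]
This contradicts Lemma \ref{lm:real} for the tuples $\<\alpha^t,\dots,\alpha^t,f(\alpha^t)\>$.

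\smallskip
(d) We drop the index $\nu$. Put $d(\alpha,\alpha)=0$. For $\alpha\ne\gamma$ put $d(\alpha,\gamma)=2^{-m}$, where $m$ is least with $\gamma\notin U(\alpha,m)$. By Claim \ref{cl:sym} the function $d$ is symmetric, and $\{\gamma:d(\alpha,\gamma)<2^{-m}\}=U(\alpha,m)$. So $X$ is semimetrizable. The map sending $\alpha$ to the sequence of its $k$-types, $k<\omega$, is a continuous injection into a countable product of countable discrete spaces. This gives the coarser separable metrizable topology.

The compactification will be a Stone space. For $g:\omega_1\to\omega_1$, $k<\omega$ and $1\le j<\omega$, let $g_{k,j}(\gamma)$ be the $j$th element of $F_k(g(\gamma))$, or $g(\gamma)$ if there is no such element. Let $G$ be the countable family of maps generated from the identity by the operations $g\mapsto g_{k,j}$. By induction on the number of operations, each $g\in G$ has the following property for all sufficiently large $m$:
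\begin{equation}\label{eq:g}
\begin{gathered}
\text{if $\alpha\equiv_m\gamma$ with twin function $\sigma$,}\\
\text{then $g(\alpha)\in F_m(\alpha)$ and $g(\gamma)=\sigma(g(\alpha))$.}
\end{gathered}
\end{equation}
Let $\mc B_0$ consist of the sets $\{\gamma:g(\gamma)\equiv_k\xi\}$ and $\{\gamma:\rho(g(\gamma),\gamma)=r\}$, for $g\in G$, $\xi<\omega_1$ and $k,r<\omega$. By (T1) the family $\mc B_0$ is countable, and by \eqref{eq:g} its members are clopen. By \eqref{eq:g} and Claim \ref{cl:copy}, the sets
\[
E(\xi,g)=\{\gamma:\xi\sim_\gamma g(\gamma)\}\qquad(\xi<\omega_1,\ g\in G)
\]
are clopen too. Let $\mc B$ be the algebra of sets generated by them and by $\mc B_0$. By \eqref{eq:U} it contains every $U(\alpha,m)$. So the Stone space of $\mc B$ is a Hausdorff compactification of $X$. To see that it is first countable, it suffices to show that each of its points $\mathfrak u$ is a $G_\delta$.

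By (T3), for each $g\in G$ there is at most one ordinal $\xi_g$ such that $\{\gamma:g(\gamma)\equiv_k\xi_g\}\in\mathfrak u$ for all $k$. Let $\mc C$ consist of $\mc B_0$ and the sets $E(\xi_g,g)$ for which $\xi_g$ exists. Since $\mc C$ is countable, it is enough to prove that an ultrafilter $\mathfrak v$ which agrees with $\mathfrak u$ on $\mc C$ equals $\mathfrak u$. We show by induction on $\xi$ that they agree on $E(\xi,g)$ for all $g\in G$.

If $\xi=\xi_g$, this holds by assumption. If $\{\gamma:g(\gamma)\equiv_0\xi\}\notin\mathfrak u$, then neither ultrafilter contains $E(\xi,g)$. In the remaining case there is $k$ such that
\[
W=\{\gamma:g(\gamma)\equiv_k\xi\text{ and }g(\gamma)\not\equiv_{k+1}\xi\}\in\mathfrak u\cap\mathfrak v.
\]
Write $F_k(\xi)=\{\zeta_1<\dots<\zeta_p\}$. By \eqref{eq:s}--\eqref{eq:acc}, on $W$ the set $E(\xi,g)$ coincides with a finite Boolean combination of the sets $E(\zeta_j,g_{k,j})$, $j<p$, and the sets $\{\gamma:\rho(g(\gamma),\gamma)=r\}$. Here $r$ ranges over the finitely many numbers which occur in the labels of $\zeta_1,\dots,\zeta_p$. The two ultrafilters agree on all these sets, and hence on $E(\xi,g)$. This proves (d).

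\smallskip
It remains to derive the consequences. Left-separated and right-separated spaces are weakly separated, and so are the subspaces of the Sorgenfrey line. Since $X_\nu$ embeds into $X_\nu^n$, (a) shows that $X_\nu$ is hereditarily separable and hereditarily Lindel\"of, and that no uncountable subspace of it embeds into the Sorgenfrey line. Having a countable network passes to finite powers and to subspaces. So by (b) no uncountable $Y\subset X_\nu$ has a countable network. As $Y$ is separable, it is not metrizable, and in particular it is not discrete.

By (c) no uncountable space embeds into two different spaces $X_\nu$. Hence every basis for the uncountable first countable regular spaces has at least $2^{\omega_1}$ members. On the other hand, the first countable regular topologies on the set $\omega_1$ form a basis, and there are at most $(2^{\omega_1})^{\omega_1}=2^{\omega_1}$ of them.
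\qedref{tm:main}

\end{document}
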